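\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[theor]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}\newcommand{\VV}{\mathbb V}\newcommand{\PP}{\mathbf P}
\newcommand{\HH}{\mathbf H}\newcommand{\MM}{\mathbf M}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}
\newcommand{\fh}{\mathfrak h}\newcommand{\fs}{\mathfrak s}\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\adeg}{\widehat{\deg}\,}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\gr}{gr}
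\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{On the Shimura locus of a Lefschetz pencil}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baldi, Klingler and Ullmo conjectured that the Hodge locus of a $\Z$-variation of Hodge structures of level at least $3$ is algebraic. Their results leave open its part of zero period dimension. We prove a finiteness theorem for an infinite collection of such special points. In every Lefschetz pencil over $\Qbar$ of hypersurfaces of dimension $n\geq 3$ and degree $d\geq n+2$, only finitely many members have cohomology motivated by elliptic curves and CM abelian varieties and a transcendental part without complex multiplication. The elliptic curves, the CM varieties and the correspondences may all vary. The proof rests on a height bound, which comes from comparing the slopes of the two highest Hodge bundles.
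\end{abstract}
\maketitle
\tableofcontents

\section{Motivation and main result}

\subsection{The Hodge locus of zero period dimension}
Let $\VV$ be a polarizable $\Z$VHS on a smooth connected complex quasi-projective variety $S$. Its Hodge locus, where the Mumford--Tate group drops, is a countable union of algebraic subvarieties \cite{CDK}. Assume that the generic adjoint Mumford--Tate group is simple and that $\VV$ has level at least $3$. Baldi, Klingler and Ullmo proved that the components of positive period dimension then have an algebraic union, and they conjectured the same for the whole Hodge locus \cite[Theorem 1.5 and Conjecture 3.5]{BKU}.

On a curve the whole question concerns the part of zero period dimension, and the conjecture says that the Hodge locus is finite. The basic example is a Lefschetz pencil of hypersurfaces.

\subsection{The Shimura locus}
A natural first piece of the Hodge locus is the set of points whose Hodge datum is a Shimura datum. Klingler asked whether this set can be Zariski-dense when $\VV$ is not of Shimura type \cite[Question 5.8]{Kli}, \cite[Question 3.20]{BKU}. Its part of positive period dimension is treated in \cite[Corollary 3.21]{BKU}.

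The question goes beyond the Andr\'e--Oort conjecture, since the Shimura subvarieties met by the period image may have positive dimension. The simplest ones are products of modular curves and CM points, embedded in all possible ways. They lead to the following notion. We use Andr\'e's category of motives \cite{And}, in which every algebraic correspondence defines a morphism.

\begin{defi}
A motive over $\Qbar$ is \emph{of elliptic type} if it lies in the Tannakian category generated by all elliptic curves and all CM abelian varieties over $\Qbar$.

The \emph{transcendental part} of a pure $\Q$-Hodge structure is the smallest Hodge substructure whose complexification contains the last non-zero step of the Hodge filtration.
\end{defi}

\subsection{A finiteness result}

\begin{theor}\label{main}
Let $n\geq3$ and $d\geq n+2$. Consider any Lefschetz pencil over $\Qbar$ of hypersurfaces of degree $d$ in $\PP^{n+1}$. It has only finitely many smooth members $X_s$, $s\in\PP^1(\Qbar)$, such that the motive $H^n(X_s)$ is of elliptic type and its transcendental part is not CM.
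\end{theor}

This applies for instance to quintic threefolds. No bound is assumed on the degree or the height of $s$, on the isogeny classes of the elliptic curves, on the CM fields, or on the correspondences.

\begin{cor}\label{hodge}
Assume the Hodge conjecture. Then Theorem \ref{main} holds for all complex members, with Hodge structures in place of motives.
\end{cor}

\begin{rmk}
Theorem \ref{main} is unconditional, but it falls well short of \cite[Conjecture 3.5]{BKU}, and it answers only a part of Klingler's question. It concerns motivated classes, because the proof needs Galois conjugation. It leaves out the members with CM transcendental part. It is restricted to elliptic curves because it uses an open image theorem which is polynomial in the degree and the height.
\end{rmk}

\section{Ample Hodge bundles and atypical points: results}

\subsection{The general statement}\label{setting}
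Let $K\subset\Qbar\subset\C$ be a number field, $S$ a smooth geometrically connected curve over $K$ with completion $\overline S$, and $f:X\to S$ a smooth projective morphism. Fix $w>0$ and put $\VV=R^wf_*\Z/(\text{torsion})$. Let $V_s$ be the motive $H^w(X_s)$.

Let $\HH$ be the connected algebraic monodromy group of $\VV$. At each point its Lie algebra has a Hodge decomposition $\fh_\C=\bigoplus\fh^i$, where $\fh^i=\fh^{i,-i}$. If $\fh$ is absolutely simple, the level of $\VV$ is the largest $i$ with $\fh^i\neq0$.

After a finite cover of $S$ the local monodromies are unipotent. Let $\overline\cV$ be Deligne's canonical extension to $\overline S$, let $\cE^j=\gr_F^j\overline\cV$, and let $a$ be the largest integer with $\cE^a\neq0$.

\begin{defi}
We say that $\VV$ has \emph{increasing top slopes} if the vector bundle $\Hom(\cE^a,\cE^{a-1})$ on $\overline S$ is non-zero and ample.
\end{defi}

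This does not depend on the cover. Let $\mathrm{Ell}(S)$ be the set of $s\in S(\Qbar)$ such that $V_s$ is of elliptic type and its transcendental part is not CM.

\begin{theor}\label{general}
Suppose that $\fh$ is absolutely simple, and that $\VV$ has level at least $3$ and increasing top slopes. Then $\mathrm{Ell}(S)$ is finite.
\end{theor}

\subsection{Heights and Galois orbits}
Fix a Weil height $h\geq1$ on $\overline S$ attached to an ample divisor, and put $\delta(s)=[K(s):K]$. For an elliptic curve $E$ let $\fsl(E)$ be the motive of trace zero endomorphisms of $H^1(E)$. The step $F^1$ of its de Rham realization is the line $\omega_E^{\otimes2}$. So a morphism $\rho:\fsl(E)\to\End(V_s)$ induces linear maps
\[
\rho^j:\omega_E^{\otimes2}\longrightarrow\cG^j_s,\qquad\text{where }\cG^j:=\Hom(\cE^{j-1},\cE^j).
\]
We call $\rho$ an \emph{action} if it is a morphism of Lie algebras whose image preserves the polarization infinitesimally. A \emph{denominator} of $\rho$ is an integer $m\geq1$ such that $m\rho$ maps $\fsl(H^1(E,\Z))$ into $\End(\VV_s)$.

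The arithmetic content of Theorem \ref{general} is the following statement.

\begin{theor}\label{orbits}
Suppose that $\VV$ has increasing top slopes. There is a constant $c$ such that every $s\in\mathrm{Ell}(S)$ satisfies
\[
h(s)\leq c\,(1+\log\delta(s)),
\]
and admits an action $\rho:\fsl(E)\to\End(V_s)$ with $\rho^a\neq0$ which has a denominator $m\leq c\,\delta(s)^c$.
\end{theor}

Here is the idea. In a tensor construction on elliptic curves, going one step down in the Hodge filtration lowers the arithmetic degree by twice a Faltings height. In a Lefschetz pencil, the first step down raises it by at least $h(s)$, up to a bounded error. These two facts are compatible only if the denominator $m$ is exponentially large in $h(s)$. The open image theorem bounds $m$ polynomially.

\subsection{Related work}
We follow the strategy of Pila and Zannier \cite{PZ}. The closest model for our height bound is the treatment of asymmetric curves in $Y(1)^n$ by Habegger \cite{Hab} and Habegger--Pila \cite{HP12}. There an inequality between the degrees of two line bundles is played against the behaviour of the Faltings height under isogeny. The idea of measuring Hodge bundles through $p$-adic Hodge theory comes from Kato \cite{Kato}, Koshikawa \cite{Kos} and Pila--Shankar--Tsimerman \cite{PST}. Section \ref{heightsec} is an instance of it.

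Other height bounds for atypical points come from $G$-functions and related interpolation methods. See Daw--Orr \cite{DO} and, in higher weight, Urbanik \cite{Urb}. Such methods have recently given the Zilber--Pink conjecture for curves in $\mathcal A_2$ \cite{OAI} and in $Y(1)^3$ \cite{Pap}, and the density of algebraic Hodge generic points \cite{BBU}. The two Zilber--Pink theorems concern level one. Our argument uses no $G$-functions. It also needs no point of infinite local monodromy, and a Lefschetz pencil has no such point when $n$ is even.

\subsection{Outline of the paper}
Section \ref{prelim} fixes the setting. Section \ref{heightsec} proves the height inequality, and Section \ref{orbitsec} deduces Theorem \ref{orbits}. Section \ref{countsec} contains the counting argument and proves Theorem \ref{general}. Section \ref{hypsec} treats hypersurfaces.

\section{Preliminaries}\label{prelim}

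\subsection{Reductions and notation}
Theorems \ref{general} and \ref{orbits} are unaffected if we enlarge $K$, remove finitely many points of $S$, or pass to a finite cover. We therefore assume the following.
\begin{enumerate}
\item The \'etale sheaf $\VV/3$ is constant on $S$.
\item The morphism $f$ extends to a projective semistable morphism $\overline X\to\overline S$. Its relative logarithmic de Rham cohomology in degree $w$ is then $\overline\cV$.
\item This morphism spreads out to a semistable morphism over the ring of $\Sigma$-integers of $K$, for a finite set of primes $\Sigma$ containing $2$. The logarithmic Hodge and de Rham cohomology sheaves of this model are locally free, and its Hodge spectral sequence degenerates.
\end{enumerate}
The letters $c$ and $\eta$ denote positive constants depending only on these data. They may change from line to line, and the same convention applies to $\ll$. Sums over places are weighted as for absolute heights. We write $h_F$ for the stable Faltings height, which is bounded below on elliptic curves.

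\subsection{Motives}
We use the following facts from \cite{And}. Motives over $\Qbar$ form a semisimple Tannakian category. The motivic Galois group of an abelian variety is its Mumford--Tate group. If a motive is defined over a number field $F$, then $G_F=\mathrm{Gal}(\Qbar/F)$ acts on its motivated classes through a finite quotient, compatibly with all the $\ell$-adic realizations.

Motivated classes are built from algebraic classes and inverses of Lefschetz isomorphisms. Hence they are compatible with the $p$-adic de Rham comparison. Integrality of a morphism can be read on its $\ell$-adic realizations, so it is preserved by Galois conjugation.

\begin{lem}\label{level}
For $s\in S(\Qbar)$, all motivated classes in the tensor powers of $\End(V_s)$ are defined over $K(s)$.
\end{lem}

\begin{proof}
Intersect their $\Q_3$-span with the $3$-adic lattice. An element of $G_{K(s)}$ acts on this saturated sublattice with finite order and trivially modulo $3$. Hence it acts trivially.
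\end{proof}

\subsection{Degrees of lines}\label{lines}
Give each $\cE^j$ an adelic metric. Use the model above outside $\Sigma$, any fixed model above $\Sigma$, and smooth metrics on $\overline S$ at the archimedean places. Every line $\Lambda\subset\cG^j_s$, $s\in S(\Qbar)$, then has a normalized arithmetic degree $\adeg\Lambda$.

The function $-\adeg\Lambda$ is a Weil height on the projective bundle of lines of $\cG^j$, attached to the dual of the tautological line bundle. This line bundle is ample when the dual of $\cG^j$ is ample, and it always becomes ample after a twist from $\overline S$. Hence
\begin{equation}\label{any}
\adeg\Lambda\leq c\,h(s)\qquad\text{for all }j,
\end{equation}
and, if $\VV$ has increasing top slopes,
\begin{equation}\label{top}
\adeg\Lambda\leq-\eta\,h(s)+c\qquad\text{for }j=a.
\end{equation}

\section{A height inequality}\label{heightsec}

\begin{prop}\label{ineq}
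Let $s\in S(\Qbar)$, and let $\rho:\fsl(E)\to\End(V_s)$ be an action with denominator $m$. If $\rho^j$ is non-zero, with image $\Lambda$, then
\[
2h_F(E)\leq\adeg\Lambda+\log m+c\log h(s)+c.
\]
\end{prop}

Choose a number field $L$ over which $s$, $E$ and $\rho$ are defined and $E$ is semistable. Give $\omega_E$ its N\'eron and Faltings norms. The product formula gives
\begin{equation}\label{product}
2h_F(E)=\adeg\Lambda+\sum_v\log\|m\rho^j\|_v .
\end{equation}
We bound the three kinds of terms, uniformly in $L$.

\subsection{Archimedean places}
Fix a complex embedding of $L$, and use first the Hodge metric on $\End(V_s)$. The adjoint of an infinitesimal isometry $u$ is $u^*=-C\overline uC^{-1}$, where $C$ is the Weil operator. Therefore $\rho(u)^*=\rho(u^*)$. We also have $\tr(\rho(u)\rho(u'))=\kappa\tr(uu')$, where $\kappa$ is the index of a representation of $\fsl_2$ of fixed dimension. So $\kappa$ is bounded, and
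\begin{equation}\label{hodgenorm}
\|\rho\|_{\mathrm{Hodge}}\leq c.
\end{equation}

Let $\lambda_v\geq0$ be a local height for the boundary $\overline S-S$. By Schmid's estimates \cite{Sch}, the Hodge metrics and the fixed metrics on the $\cE^j_s$ differ by a factor at most $(2+\lambda_v(s))^c$. The archimedean weights add up to one, and $\sum_{v\mid\infty}\lambda_v(s)\ll h(s)$. By concavity of the logarithm, the archimedean places contribute at most $\log m+c\log h(s)+c$ to \eqref{product}.

\subsection{Places above $p\notin\Sigma$}
Let $T$ be a Galois-stable lattice in a de Rham representation of $G_{L_v}$. Fargues' equivalence attaches to $T$ a Breuil--Kisin--Fargues module, and hence an $\cO_{\C_p}$-lattice $\mathcal L(T)$ in $D_{\mathrm{dR}}(T)\otimes\C_p$. This construction is functorial, and it commutes with tensor products and duals \cite[\S4.3]{BMS}.

We use the following theorem of \v Cesnavi\v cius and Koshikawa \cite[Theorem 8.7]{CK}. Let $\mathcal Y$ be proper over $\cO_{L_v}$, and \'etale locally smooth over a scheme $t_0\cdots t_r=\pi$, with $\pi$ a non-zero non-unit. Suppose that its logarithmic de Rham cohomology is free in degrees $i$ and $i+1$. Then $\mathcal L(H^i_{\text{\'et}})$ is the lattice given by $H^i_{\log\mathrm{dR}}(\mathcal Y)$.

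This applies to a semistable model of $E$. It also applies to the model of $X_s$ obtained by pulling back our semistable family along the $\cO_{L_v}$-point which extends $s$.

A generator of $\omega_E^{\otimes2}$ is a trace zero endomorphism of the de Rham lattice of $E$. The morphism $m\rho$ is integral on the $p$-adic \'etale lattices. By functoriality, it sends this generator to an endomorphism of the lattice $\overline\cV_s$. The Hodge filtration of that lattice is by direct summands. Hence $\|m\rho^j\|_v\leq1$.

\subsection{Places above $p\in\Sigma$}
For $T$ as above, the Hodge--Tate filtration of $T\otimes\C_p$ has graded pieces $\gr^jD_{\mathrm{dR}}(T)\otimes\C_p(-j)$. The lattice $T\otimes\cO_{\C_p}$ induces norms on these subquotients. We call the resulting norms on $\gr^jD_{\mathrm{dR}}(T)$ the \emph{Hodge--Tate norms}.

Morphisms of lattices do not increase these norms. On $\gr\End$ they are the operator norms, because a flag of saturated sublattices splits. So $m\rho^j$ has norm at most $1$ for the Hodge--Tate norms.

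\begin{lem}
For a fixed prime $p$, the Hodge--Tate norm on $\cE^j_s$ and the norm fixed in Section \ref{lines} differ by a factor bounded independently of $s\in S(\Qbar_p)$.
\end{lem}

\begin{proof}
The local system $\VV\otimes\Z_p$ is de Rham, with unipotent monodromy at the boundary. By \cite[\S\S3.2 and 3.4]{DLLZ}, its Kummer \'etale extension to $\overline S^{\mathrm{an}}$ becomes isomorphic to $\overline\cV$ over the logarithmic de Rham period sheaf. This isomorphism respects filtrations and connections. Consequently, on the pro-Kummer \'etale site, $\VV\otimes\widehat\cO$ has a locally split filtration with graded pieces $\cE^j\otimes\widehat\cO(-j)$. At each $s$ it specializes to the Hodge--Tate filtration.

The space $\overline S^{\mathrm{an}}$ is quasi-compact. So finitely many affinoid perfectoid objects cover it, on each of which the local system and the model bundles are trivial and the filtration is split. On each of them the two trivializations differ by an invertible matrix of functions. This matrix and its inverse are bounded, which proves the lemma.
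\end{proof}

The same proof applies to the universal family over a modular curve. It compares the Hodge--Tate and N\'eron norms, uniformly in $E$. Hence the places above $\Sigma$ contribute at most $c$ to \eqref{product}. Proposition \ref{ineq} is proved. \qed

\section{Proof of Theorem \ref{orbits}}\label{orbitsec}

Let $s\in\mathrm{Ell}(S)$, and put $F=K(s)$ and $\delta=\delta(s)$.

\subsection{The elliptic factors}
The motive $V_s$ is a representation of the Mumford--Tate group of some product $B\times\prod E_i$. Here $B$ has CM, and the $E_i$ are pairwise non-isogenous elliptic curves without CM. By Goursat's lemma the derived group is $\prod\SL(H^1(E_i))$. Let $\MM\subset\GL(V_s)$ be the image of the Mumford--Tate group.

Let $E_1,\dots,E_r$ be the curves whose factor acts non-trivially, so that $r\leq\dim V_s$. We obtain a central isogeny
\[
R:\prod_{i\leq r}\SL(H^1(E_i))\longrightarrow\MM^{\mathrm{der}} .
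\]
Its differential gives injective actions $\rho_i:\fsl(E_i)\to\End(V_s)$. Let $\fs_i$ be the image of $\rho_i$.

\begin{lem}\label{nonzero}
There is an index $i_0$ with $\rho_{i_0}^a\neq0$.
\end{lem}

\begin{proof}
Let $e\in\fs_{i,\C}$ span the part of type $(1,-1)$. It kills the top Hodge piece $V_s^{a,w-a}$. If $\rho_i^a=0$, the adjoint $e^*$ kills this piece too. As $e$ and $e^*$ generate $\fs_{i,\C}$, all of $\fs_i$ kills it.

Suppose that this holds for every $i$. Then the transcendental part lies in the invariants of $\MM^{\mathrm{der}}$. So it is CM, contrary to the assumption.
\end{proof}

\subsection{Fields of definition and open image}
We use two theorems.
\begin{enumerate}
\item[(E)] (Elkies \cite{Elk}.) Let $E$ be an elliptic curve over $\Qbar$ without CM, isogenous to all its $G_F$-conjugates. Then for some squarefree $N$ it is isogenous to a curve given by a point of $X_0(N)$ whose image in the full Atkin--Lehner quotient is $F$-rational. In particular this curve and a cyclic subgroup of order $N$ can be defined over an extension of $F$ of degree at most $2^{\omega(N)}$.
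\item[(L)] (Lombardo \cite{Lom1,Lom2}.) Let $E_1,\dots,E_r$ be elliptic curves over a number field $L$, without CM and pairwise non-isogenous over $\Qbar$. Put $H=\max_i(1,h_F(E_i))$. Consider the subgroup of $\GL_2(\widehat\Z)^r$ of tuples with equal determinants. The Galois image has index at most $(c_r[L:\Q]H)^{c_r}$ in it, where $c_r$ depends only on $r$.
\end{enumerate}

By Lemma \ref{level}, each submotive $\fs_i$ is defined over $F$. So $\fsl(E_i)\simeq\fsl(\sigma E_i)$ for $\sigma\in G_F$. This forces $E_i$ and $\sigma E_i$ to be isogenous, again by Goursat's lemma.

Choose $E_i$ in its isogeny class as in (E), with an integer $N_i$. Let $L$ be the compositum of the corresponding fields. Let $U$ be the image of $G_L$ acting on $\prod H^1(E_i,\widehat\Z)$, and let $I$ be its index as in (L).

The rational cyclic subgroups give $N_i\leq I$. Since $2^{\omega(N)}\ll_\epsilon N^\epsilon$, we get $[L:\Q]\ll_\epsilon\delta I^{r\epsilon}$. Taking $\epsilon$ small in (L), we obtain
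\begin{equation}\label{index}
I\leq(c\,\delta H)^c .
\end{equation}

\subsection{Denominators}

\begin{lem}\label{denom}
The actions $\rho_i$ have a common denominator $m\leq cI^c$.
\end{lem}

\begin{proof}
We first show that commutators in $U$ act integrally on $V_s$ through $R$.

For $\sigma\in G_L$, the automorphism $\rho_i^{-1}\circ\sigma(\rho_i)$ of the absolutely simple motive $\fsl(E_i)$ is a scalar. It respects the bracket, so it is the identity. Thus $\rho_i$ is $G_L$-equivariant.

The group $\MM$ is reductive and contains the scalars. So it is the fixer of its invariants in the tensor powers of $\End(V_s)$. By Lemma \ref{level}, $\sigma$ acts on each $\ell$-adic realization of $V_s$ by an element $\mu_\sigma\in\MM(\Q_\ell)$.

Let $g_\sigma\in U$ be the image of $\sigma$. By equivariance of the $\rho_i$, the elements $\mu_\sigma$ and $g_\sigma$ have the same image in $\MM^{\mathrm{ad}}(\Q_\ell)=\mathrm{PGL}_2(\Q_\ell)^r$. A commutator depends only on such images. Hence $[\mu_\sigma,\mu_\tau]=R([g_\sigma,g_\tau])$. It follows that $R([g,g'])$ preserves $\VV_s\otimes\widehat\Z$ for all $g,g'\in U$.

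Now fix $i$, and let $u^+(t)$ and $u^-(t)$ be the upper and lower elementary matrices in the $i$-th factor. The group $U$ meets each of the groups $u^\pm(\widehat\Z)$ with index at most $I$. So $U$ contains $u^\pm(q\widehat\Z)$ for some $q\leq6I^2$ divisible by $6$. If $x=1+tt'$ is a unit, then
\[
\mathrm{diag}(x,x^{-1})=u^-(-t'/x)\,u^+(t)\,u^-(t')\,u^+(-t/x).
\]
Thus $U$ contains $\mathrm{diag}(x,x^{-1})$ for every $x\in\widehat\Z^\times$ congruent to $1$ modulo $q^2$.

Take $x_\ell=1+q^2$ for $\ell\mid q$, and $x_\ell=2$ otherwise. Then $(x^2-1)\widehat\Z=2q^2\widehat\Z$. The commutator of $\mathrm{diag}(x,x^{-1})$ with $u^+(t)$ is $u^+((x^2-1)t)$. So $u^+(2q^3)$ is a commutator in $U$, and likewise $u^-(2q^3)$.

Let $e^\pm$ be the standard nilpotent matrices, and let $k=\dim V_s$. We have shown that $\exp(2q^3\rho_i(e^\pm))$ preserves $\VV_s$. Taking logarithms, we see that $2q^3k!\,\rho_i(e^\pm)$ is integral. The elements $e^+$, $e^-$ and $[e^+,e^-]$ span $\fsl_2(\Z)$. So $(2q^3k!)^2$ is a denominator of $\rho_i$. Take the product of these integers over $i$.
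\end{proof}

\subsection{Conclusion}
Apply Proposition \ref{ineq} to $\rho^a_{i_0}$ and use \eqref{top}. We get
\[
-c\leq2h_F(E_{i_0})\leq-\eta\,h(s)+\log m+c\log h(s)+c .
\]
Hence $h(s)\ll1+\log m$.

For every $i$, some $\rho_i^j$ is non-zero, because $\rho_i$ is an injective morphism of Hodge structures. Proposition \ref{ineq} and \eqref{any} then give
\[
H\ll h(s)+\log m\ll1+\log m .
\]
By \eqref{index} and Lemma \ref{denom}, we have $m\leq(c\,\delta(1+\log m))^c$. Therefore $m\leq c\,\delta^c$ and $h(s)\ll1+\log\delta$. This proves Theorem \ref{orbits}, with $\rho=\rho_{i_0}$. \qed

\section{Proof of Theorem \ref{general}}\label{countsec}

In this section $\fh$ is absolutely simple of level at least $3$. Recall that $\fh_\C$ is generated by $\fh^{-1}$ and $\fh^1$ \cite[Proposition 7.4]{BKU}.

\subsection{Counting Hodge classes}
Put $\mathbb W=\bigwedge^3\End(\VV)$, and trivialize it on the universal cover $\widetilde S$, with fibre $W$. Choose a subset $\mathcal F\subset\widetilde S$ which surjects onto $S(\C)$. We take it to be a finite union of relatively compact discs and of strips $\{|\mathrm{Re}\,z|\leq1,\ \mathrm{Im}\,z\geq1\}$ at the cusps.

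On $\mathcal F$ the Hodge filtration is definable in $\R_{\mathrm{an},\exp}$, by the nilpotent orbit theorem \cite{Sch}. Let $\mathcal F_T$ be obtained from $\mathcal F$ by cutting the strips at $\mathrm{Im}\,z=T$.

\begin{lem}\label{codim}
Let $b\in W_\R$ be of type $(0,0)$ at some point, and not fixed by $\HH$. Let $\fh_b$ be its annihilator. Then $\fh_b^{<0}$ has codimension at least $2$ in $\fh^{<0}$.
\end{lem}

\begin{proof}
This is a case of \cite[Proposition 7.5]{BKU}, and we give a direct argument. The proper subalgebra $\fh_b$ is a real Hodge substructure. So $\fh_\R=\fh_b\oplus\mathfrak q$, where $\mathfrak q$ is its orthogonal for the Killing form. Generation in degrees $\pm1$ gives $\mathfrak q^{-1}\neq0$.

Suppose that the codimension is one. Then $\mathfrak q$ has degrees in $\{-1,0,1\}$. So for $i\geq3$ the space $\fh^i$ lies in $\fh_{b,\C}$ and kills $\mathfrak q$. The annihilator of $\mathfrak q$ in $\fh_b$ is then a non-zero proper ideal of $\fh_\R$, which is absurd.
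\end{proof}

\begin{prop}\label{count}
Consider the points $z\in\mathcal F_T$ at which $W$ contains an integral Hodge class of Hodge norm at most $T$ which is not fixed by $\HH$. For every $\epsilon>0$, their number is $O_\epsilon(T^\epsilon)$.
\end{prop}

\begin{proof}
By Schmid's estimates, such a class has coordinates at most $cT^c$ in a fixed basis of $W$. Consider the definable set
\[
Z=\{(b,z)\in W_\R\times\mathcal F:\ b\in F^0_z,\ \fh b\neq0\}.
\]
Suppose that the bound fails. We apply the form of the Pila--Wilkie theorem given in \cite[Corollary 7.2]{HP16}. It provides a real analytic arc $(b(t),z(t))$ in $Z$, with $b(t)$ semi-algebraic and $z(t)$ non-constant.

The period map $\widetilde\Phi$ takes its values in a flag variety $D^\vee$, homogeneous under $\HH(\C)$. Let $Y\subset W_\C\times D^\vee$ be the Zariski closure of the arc $(b(t),\widetilde\Phi(z(t)))$. It is irreducible, and its projection to $W_\C$ has dimension at most one.

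An algebraic subset of $D^\vee$ which contains all the $\widetilde\Phi(z(t))$ contains $\widetilde\Phi(\widetilde S)$, because $\widetilde S$ is a connected Riemann surface. It then contains a monodromy orbit, so it equals $D^\vee$. Hence $\dim Y\geq\dim D^\vee$.

Fix $t$, and put $b=b(t)$. By the theorem on dimensions of fibres, the variety $\{x\in D^\vee:b\in F^0_x\}$ has codimension at most one at $\widetilde\Phi(z(t))$. Its tangent space there is contained in $\fh_b^{<0}$. This contradicts Lemma \ref{codim}.
\end{proof}

\subsection{End of the proof}
Let $s\in\mathrm{Ell}(S)$, and take $\rho$ and $m$ as in Theorem \ref{orbits}. For $\sigma\in G_K$, the conjugate $\sigma(\rho):\fsl(\sigma E)\to\End(V_{\sigma s})$ is an action with denominator $m$, and $\sigma(\rho)^a\neq0$.

Let $b_\sigma$ be the image of a generator of $\bigwedge^3\fsl(H^1(\sigma E,\Z))$ under $\bigwedge^3(m\sigma(\rho))$. It is a non-zero integral Hodge class in $\mathbb W_{\sigma s}$. By \eqref{hodgenorm} its norm is at most $cm^3$.

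We claim that $\HH$ does not fix $b_\sigma$. Otherwise $\HH$ normalizes the image $\fs$ of $\sigma(\rho)$. As $\fh$ is simple of dimension greater than $3$, the group $\HH$ then centralizes $\fs$. By the theorem of the fixed part, $\fs$ extends to a constant subvariation of $\End(\VV)$ on a finite cover. A generator of $F^1\fs_\C$ gives a global section of the pull-back of $\cG^a$, and this section is non-zero above $\sigma s$. This is impossible, since the dual of $\cG^a$ is ample. The claim follows.

By Liouville's inequality, a lift $z$ of $\sigma s$ to one of the strips has $\mathrm{Im}\,z\ll\delta(s)h(s)$. So the $\delta(s)$ conjugates of $s$ are all counted by Proposition \ref{count}, with $T=c\,\delta(s)^c$. Taking $\epsilon$ small, we find that $\delta(s)$ is bounded. Theorem \ref{orbits} now bounds $h(s)$, and Northcott's theorem concludes. \qed

\section{Applications to hypersurfaces}\label{hypsec}

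\subsection{Proof of Theorem \ref{main}}
Let $F_t=t_0F_0+t_1F_1$ be the pencil. Its monodromy group is that of the universal family. So $\HH$ is the symplectic or special orthogonal group of the primitive cohomology \cite{Bea}, and $\fh$ is absolutely simple. As $d\geq n+2$, we have $a=n$. The level is $n$ for odd $n$, and at least $n-1$ for even $n$. In both cases it is at least $3$. By Theorem \ref{general}, it remains to prove the following.

\begin{prop}
The variation $R^nf_*\Z$ has increasing top slopes.
\end{prop}

\begin{proof}
Let $\pi:\overline S\to\PP^1$ be a double cover branched at all the singular members, and put $\mathcal N=\pi^*\cO(1)$. The pulled-back family $X'\subset\PP^{n+1}\times\overline S$ has one ordinary double point above each singular member.

Blow up these points in $\PP^{n+1}\times\overline S$. Call the result $P$, and let $\overline X$ be the strict transform of $X'$. Both are semistable over $\overline S$, and the union of $\overline X$ with the singular fibres of $P$ has normal crossings.

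The singularities of $X'$ are canonical, so adjunction gives
\[
\cE^n=H^0(\PP^{n+1},\cO(d-n-2))\otimes\mathcal N .
\]

Let $\Omega$ be the standard generator of $K_{\PP^{n+1}}(n+2)$. Over $S$, Griffiths' residue \cite{Gri} gives a surjection
\begin{equation}\label{res}
H^0(\PP^{n+1},\cO(2d-n-2))\otimes\mathcal N^{\otimes2}\longrightarrow\cE^{n-1},\qquad
A\longmapsto\mathrm{Res}\,\frac{A\,\Omega}{F_t^2}.
\end{equation}
Here we use that $H^{n-1,1}$ is primitive for $n\geq3$.

We show that \eqref{res} extends over $\overline S$. Near a double point, $X'$ has an equation $z_1^2+\dots+z_{n+1}^2=u^2$, where $u$ is a parameter on $\overline S$. As a relative logarithmic form on $P$, the form $dz_1\wedge\dots\wedge dz_{n+1}$ vanishes to order $n+1$ along the exceptional divisor. The equation of $X'$ vanishes there to order $2$. So $A\Omega/F_t^2$ has order at least $n-3\geq0$ along this divisor.

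It is therefore a relative logarithmic form with poles only along $\overline X$. The relative logarithmic de Rham complex with arbitrary poles along $\overline X$ is quasi-isomorphic to the one with logarithmic poles. Hence the residue of this form lies in $\overline\cV$, and \eqref{res} extends.

Thus $\Hom(\cE^n,\cE^{n-1})$ receives a generically surjective map from a direct sum of copies of the ample line bundle $\mathcal N$. On a curve, such a bundle is ample.
\end{proof}

\subsection{Proof of Corollary \ref{hodge}}
Let $s$ be a complex point whose Hodge structure satisfies the conditions. Its derived Mumford--Tate group is isogenous to a power of $\SL_2$. So $s$ lies in the Hodge locus, which is countable. Under the Hodge conjecture this locus is stable under $\mathrm{Aut}(\C/\Qbar)$. Hence $s$ is algebraic.

As in Section \ref{orbitsec}, keep only those curves $E_i$ without CM which act non-trivially. Under the Hodge conjecture each $\fsl(E_i)$ is a submotive of $\End(V_s)$, and so are its conjugates under $\mathrm{Aut}(\C/\Qbar)$. The conjugates of $E_i$ therefore lie in finitely many isogeny classes, so $j(E_i)$ is algebraic. The CM factors are defined over $\Qbar$ as well. Thus the motive $V_s$ is of elliptic type, and Theorem \ref{main} applies. \qed

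\end{document}
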